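\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Var}{\mathcal{V}_{\mathbb{C}}}
\def\AA{\mathbb A}
\def\LLL{\mathbb L}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\cH{\mathcal H}
\def\cC{\mathcal C}
\def\rH{\mathrm H}
\def\mm{\mathfrak m}
\def\pp{\mathfrak p}
\def\nn{\mathfrak n}
\def\bb{\mathfrak b}
\def\uu{\mathfrak u}
\def\sx{\mathsf x}
\def\sy{\mathsf y}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ini}{in}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newenvironment{definition}
{\smallskip\noindent{\bf Definition\/}:}{\smallskip\par}
\newenvironment{remark}
{\smallskip\noindent{\bf Remark\/}.}{\smallskip\par}
\newenvironment{proof}
{\noindent{\bf Proof\/}.}{{ $\square$}\smallskip\par}

\title{The local factor in the generating series of Hilbert schemes of points in higher dimensions
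\footnote{Math. Subject Class.: 14C05, 14G10, 55R80}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generating series of classes of Hilbert schemes of points on a smooth variety $X$ of dimension $d$ is a power of the series of punctual Hilbert schemes, which is unknown for $d\ge3$. We compute the $n$th coefficient of the latter series modulo $\LLL^\nu$, where $\nu\ge(1-1/d)\,n-(d-3)/2$, together with the integral cohomology of the punctual Hilbert scheme in the corresponding degrees. For $d\ge4$ we obtain the rational cohomology of the Hilbert scheme of $n$ points on $X$ up to the degree $3n/2-\mathrm{const}$, and we show that the factor $3/2$ is the best possible.
\end{abstract}

\section*{Introduction.}

Let $K_0(\Var)$ be the Grothendieck ring of complex quasi-projective varieties and let $\LLL$ be the class of the affine line. Denote by $H^n_X$ the Hilbert scheme of subschemes of length $n$ of a variety $X$, and by $\cH_n=H^n_{\AA^d,0}$ that of subschemes of $\AA^d$ supported at the origin. S.M.~Gusein-Zade, I.~Luengo and A.~Melle--Hern\'andez \cite{GLM} proved that, for $X$ smooth of dimension $d$,
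\begin{equation}\label{glm}
\HH_X(t):=1+\sum_{n\ge1}[H^n_X]\,t^n=\Bigl(1+\sum_{n\ge1}[\cH_n]\,t^n\Bigr)^{[X]},
\end{equation}
the power being taken in their power structure over $K_0(\Var)$. This identity does not say what the base of the power is, and it does not apply to Betti numbers, which are not additive. For $d=2$ both points were settled in \cite{ES} and \cite{Got}. For $d\ge3$ the classes $[\cH_n]$ with $n\le8$ were found in \cite{GMMR}. The closest general results concern $d$ large in comparison with $n$. The class $[\cH_n]$ is congruent to that of the Grassmannian $\mathrm{Gr}(n-1,d)$ modulo $\LLL^{d-n+2}$ (\cite{GMMR}, see also \cite{AGMMR}). The cohomology of $H^n_{\AA^d}$, which is that of $\cH_n$ by \cite{Tot}, is $\Z[c_1,\ldots,c_{n-1}]$ in degrees at most $2d-2n+2$ (\cite{HJNTY}). These statements are empty when $d$ is fixed and $n$ is large.

Here we show (Theorem~\ref{main}) that, for all $d\ge2$ and $n\ge1$,
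\begin{equation}\label{cong}
[\cH_n]\equiv\prod_{i=1}^{n-1}\frac1{1-\LLL^i}\pmod{\LLL^{\nu(n)}},\qquad
\nu(n)=\max\Bigl\{d,\ \Bigl\lceil\frac{d-1}{d}\,n-\frac{d-3}{2}\Bigr\rceil\Bigr\},
\end{equation}
and that $\rH^*(\cH_n;\Z)=\Z[c_1,\ldots,c_{n-1}]$ in degrees at most $2\nu(n)-2$. For surfaces the exponent is $\lfloor n/2\rfloor+1$ and is exact. For $d\ge3$ it grows faster than $n/2$, and this has a global consequence (Theorem~\ref{global}). The rational cohomology of $H^n_X$ is that of the symmetric power $S^n(X\times\C P^\infty)$ up to the degree $\kappa n-\mathrm{const}$, where $\kappa=3/2$ for $d\ge4$ and $\kappa=4/3$ for $d=3$. For surfaces the same statement holds only up to a degree close to $n$. For every $d\ge4$ the factor $3/2$ cannot be increased (Theorem~\ref{sharp}). We do not know the best exponent in (\ref{cong}) for $d\ge3$, nor the best $\kappa$ for $d=3$.

The method is to forget one coordinate, to fix the resulting module, and to let the forgotten coordinate run over its endomorphisms. For commuting matrices this idea goes back to \cite{FF}; see also \cite{Hu}. The use of a Fitting ideal in Proposition~\ref{endo} is borrowed from the numerical criterion of Wiles and Lenstra \cite{Len}. The passage from local to global cohomology follows the pattern of \cite{KM} and uses the higher Hochschild complexes of \cite{Pir}.

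\section{Divisibility by powers of $\LLL$.}

Throughout, $d\ge2$, $S$ is the ring of polynomials in $d$ variables and $\mm\subset S$ is the ideal of the origin. Points of $\cH_n$ are regarded as ideals $I\subset S$. The $c_i$ are the Chern classes of the bundle with the fibre $\mm/I$. Until Section~4, cohomology has integer coefficients. Recall that constructible sets have classes in $K_0(\Var)$ and that a bijective morphism preserves the class.

\begin{definition}
A variety $V$ is {\em $k$-small} if $[V]$ is divisible by $\LLL^k$ and $\rH^i_c(V)=0$ for $i<2k$.
\end{definition}

A variety filtered by closed subvarieties with $k$-small differences is $k$-small. A vector bundle of rank $l$ over a $k$-small variety is $(k+l)$-small. If $W$ is closed in a projective variety $V$ and $V\setminus W$ is $k$-small, then $[V]\equiv[W]\bmod\LLL^k$ and $\rH^i(V)\cong\rH^i(W)$ for $i\le2k-2$.

We shall use two theorems of Rosenlicht (\cite{Ros}, \cite{Pop}), in the form obtained from their generic versions by noetherian induction.
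\begin{enumerate}
\item[(R1)] A variety with an action of an algebraic group has a finite filtration by invariant closed subvarieties whose differences have geometric quotients.
\item[(R2)] If the group is unipotent, the differences can be taken of the form $\AA^l\times\Sigma$, the orbits being the sets $\AA^l\times\{\mathrm{point}\}$.
\end{enumerate}

\begin{proposition}\label{limit}
Suppose that $k\le d$, or that $n$ is sufficiently large in terms of $k$ and $d$. Then $[\cH_n]\equiv\prod_{i=1}^{n-1}(1-\LLL^i)^{-1}\bmod\LLL^k$, and the map $\Z[c_1,\ldots,c_{n-1}]\to\rH^*(\cH_n)$ is bijective in degrees at most $2k-2$.
\end{proposition}

\begin{proof}
Let $l=n+k$ and let $\mm$ act on $\C^l$ by zero. Consider the projective variety $Q$ of submodules $K\subset\mm\oplus\C^l$ whose quotient has length $n-1$ and is supported at the origin. It contains the closed subvarieties $\cH_n=\{K\supset\C^l\}$ and $G=\{K\supset\mm\}$. The variety $G$ is the Grassmannian of $(n-1)$-dimensional quotients of $\C^l$, for which the statement holds. The universal quotient bundle on $Q$ restricts to the tautological ones. So it is enough to prove that $Q\setminus G$ and $Q\setminus\cH_n$ are $k$-small.

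A submodule $K$ is given by $J=K\cap\mm$, by its image $W$ in $\C^l$, and by an arbitrary element of $\Hom_S(W,\mm/J)$. Outside $G$ this space has dimension at least $\dim W\ge k$. Hence $Q\setminus G$ is filtered by vector bundles of rank at least $k$.

Equally, $K$ is given by $W=K\cap\C^l$, of some codimension $r$, by its image $J\in\cH_{n-r}$ in $\mm$, and by an element of $\Hom_S(J,\C^l/W)$. This space has dimension $r\mu(J)$, where $\mu(J)=\dim J/\mm J\ge d$. Outside $\cH_n$ one has $r\ge1$, which settles the case $k\le d$. In general only the strata with $r<k$ and $\mu(J)<k$ remain. Thus we have to show that the sets $\{J\in\cH_m:\mu(J)=\mu\}$ with $\mu<k$ are $k$-small for large $m$.

These sets are invariant under the unipotent group of formal coordinate changes tangent to the identity (which acts through a finite-dimensional quotient). By (R2) it suffices to bound $m$ under the assumption that the orbit of $J$ has dimension less than $k$. Let $x_1,\ldots,x_d$ be the coordinates. The tangent space to the orbit is the submodule $\sum_i\mm^2\partial_i$ of $\Hom_S(J,S/J)$. It has length less than $k$, so $\mm^{k+1}\partial_iJ\subset J$. Put $J'=J+\partial_iJ$. The module $J'/J$ has fewer than $k$ generators and is killed by $\mm^{k+1}$, so its length is at most some $C=C(k,d)$. For a monomial order one has $\ini J'\supset(\ini J:x_i)$. Therefore
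$$
\dim S/(\ini J+(x_i))=\dim(\ini J:x_i)/\ini J\le C,
$$
and $x_j^C\in\ini J$ for $j\ne i$. Since $d\ge2$ and $i$ is arbitrary, this holds for all $j$. Hence $m\le C^d$.
\end{proof}

\section{Subschemes as modules over a smaller ring.}

Put $e=d-1$, $\Lambda=\C[y_1,\ldots,y_e]$, $S=\Lambda[x]$ and $\pp=(y_1,\ldots,y_e)$. To an ideal $I$ of finite colength we attach the $\Lambda$-module $N=S/I$ and the spaces $N_k=\pp^kN/\pp^{k+1}N$. Put $a=\dim N_0$.

\begin{definition}
The module $N$ (and the ideal $I$) is {\em essential} if every element of $N$ killed by $\pp$ lies in $\pp N$.
\end{definition}

Let $J\subset\pp$ be an ideal of $S$ such that $\pp/J$ has finite length and is supported at the origin, and let $R=S/J$. The image of $\Ann_R\pp$ in $S/\pp=\C[x]$ contains a power of $x$, so it is an ideal $(x^\alpha)$ with $\alpha=\alpha(J)$.

\begin{proposition}\label{lifts}
Let $h\in\C[x]$ be monic of degree $a$. Ideals $I$ with $I\cap\pp=J$ and $I+\pp=(h)+\pp$ exist if and only if $x^\alpha$ divides $h$. They then form an affine space over $\Ann_{\pp/J}\pp$. The $\Lambda$-module $S/I$ depends only on $J$ and $a$, and it is essential if and only if $a=\alpha$.
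\end{proposition}

\begin{proof}
The ideal $I/J$ maps isomorphically onto $(h)\subset\C[x]$. So it is killed by $\pp$ and is generated by a lift of $h$ to $\Ann_R\pp$. Conversely, every such lift defines an ideal $I$. The preimage in $R$ of the space of polynomials of degree less than $a$ is a $\Lambda$-submodule which maps isomorphically onto $S/I$. It contains an element of $\Ann_R\pp$ outside $\pp/J$ exactly when $a>\alpha$.
\end{proof}

Now let $I\in\cH_n$. Then $N_0=\C[x]/(x^a)$ has the flag $F_l=x^lN_0$. The space $N_1$ is a quotient of $\C[x]^e$, so
$$
N_1\cong\bigoplus_{i=1}^e\C[x]/(x^{\lambda_i}),\qquad a\ge\lambda_1\ge\ldots\ge\lambda_e\ge0 .
$$
The algebra $E=\End_\Lambda N$ acts on $N_0$. Let $\bb\supset\nn\supset\nn'$ be the subspaces of $E$ consisting of the elements which map every $F_l$ into $F_l$, into $F_{l+1}$ and into $F_{l+2}$ respectively. Put
$$
\rho(I)=\dim\bb/\nn,\qquad\omega(I)=\dim\nn/\nn'.
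$$
The next statement is the main estimate.

\begin{proposition}\label{endo}
If $I\in\cH_n$ is essential, then $\lambda_1\ge1$ and there is an integer $\tau\ge0$ such that
$$
\rho(I)\le\lambda_1,\qquad\omega(I)\le\lambda_1-1+\tau,\qquad n\ge\lambda_1+\sum_{i=1}^e\lambda_i+\frac{\tau(\tau+3)}2 .
$$
\end{proposition}

\begin{proof}
If $\lambda_1=0$, then $\pp N=0$ and $N$ is not essential. For $k\ge1$ let $T_k$ be the image in $N_0$ of $\{u\in N:\pp u\subset\pp^kN\}$. These subspaces decrease and are $E$-invariant, hence are members of the flag. One has $T_1=N_0$ and $T_2=F_{\lambda_1}$, and $T_k=0$ for large $k$ since $N$ is essential. Let $\tau$ be the number of distinct non-zero subspaces among $T_2,T_3,\ldots$

Suppose that $\theta\in E$ acts by zero on $N_0/T_2$. Then $\pp\theta(N)\subset\pp^2N$, so $\theta(\pp^kN)\subset\pp^{k+1}N$ and $\theta(T_k)\subset T_{k+1}$ for all $k\ge1$. Thus the action of $E$ on all the quotients $T_k/T_{k+1}$ factors through the image of $E$ in $\End(N_0/T_2)$, where $\dim N_0/T_2=\lambda_1$. In particular, an element of $\bb$ whose first $\lambda_1$ diagonal entries vanish is nilpotent on $N_0$ and lies in $\nn$. This gives $\rho\le\lambda_1$.

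The subspace $\nn'\subset\nn$ is cut out by the subdiagonal entries $F_{l-1}/F_l\to F_l/F_{l+1}$, $0<l<a$. For exactly $\tau$ values of $l$ the space $F_l$ is one of the $T_k$. Each of the other entries is an entry of the action on some $T_k/T_{k+1}$. So it is a linear form on the image $\bar\nn$ of $\nn$ in $\End(N_0/T_2)$, and it vanishes on $x\bar\nn$. The dimension of $\bar\nn/x\bar\nn$ equals that of $\{\theta\in\bar\nn:x\theta=0\}$. Such a $\theta$ maps $N_0/T_2$ to the last line of the flag and kills this line, so the dimension is at most $\lambda_1-1$. This gives the bound for $\omega$.

Finally we show that $\dim T_k\le\dim N_k$ for $k\ge2$. The Fitting ideal of the $S$-module $\pp^kN$ annihilates it. Modulo $\pp$ it is the Fitting ideal of the $\C[x]$-module $N_k$, that is, $(x^{\dim N_k})$. So some $f\equiv x^{\dim N_k}\bmod\pp$ kills $\pp^kN$. If $\pp u\subset\pp^kN$, then $\pp fu=0$, and $fu\in\pp N$ because $N$ is essential. Hence $x^{\dim N_k}T_k=0$, as required. It follows that $\sum_{k\ge2}\dim N_k\ge\tau(\tau+1)/2$. Also $a=\lambda_1+\dim T_2\ge\lambda_1+\tau$. Adding these to $\dim N_1=\sum\lambda_i$ gives the last inequality.
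\end{proof}

Call a subset of a Hilbert scheme {\em saturated} if membership in it depends only on the isomorphism class of the $\Lambda$-module $S/I$.

\begin{proposition}\label{div}
Let $Z\subset\cH_n$ be constructible and saturated. If $n-1-\omega(I)\ge k$ for all $I\in Z$, then $[Z]$ is divisible by $\LLL^k$.
\end{proposition}

\begin{proof}
Give the monomial $y^ux^l$ the degree $(u,l)\in\Z^e\times\Z$ and order the degrees lexicographically. Let $\xi=(0,1)$ be the degree of $x$. Filter $S/I$ by the spans of the monomials of degree at least $\gamma$. The associated graded module is $V=S/I_0$ for a monomial ideal $I_0$. It is enough to treat the part $Z'$ of $Z$ with a given $I_0$.

Let $\sy^0=(\sy^0_1,\ldots,\sy^0_e)$ and $\sx^0$ be the operators of multiplication on $V$, and let $v^0=1\in V$. Consider the triples $(\sy,\sx,v)$ in which the operators commute and each component differs from that of $(\sy^0,\sx^0,v^0)$ by terms of higher degree. Let $U$ be the unipotent group of the operators $1+(\text{terms of positive degree})$. Taking the annihilator of $v$ identifies the $U$-orbits of triples with the ideals of $\cH_n$ having the given $I_0$. By (R2), the tuples $\sy$ which occur for $Z'$ have a constructible set $\Sigma$ of representatives modulo $U$.

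Fix $\sy\in\Sigma$ and a triple $(\sy,\sx,v)$. Let $\uu$ (respectively $\uu'$) be the space of the operators which commute with $\sy$ and have only terms of degree greater than $0$ (respectively than $\xi$). The stabilizer of $\sy$ is $1+\uu$. The triples with this $\sy$ form the affine space
$$
P=(\sx,v)+(\uu'\oplus V_{>0}),
$$
and all of them give points of $Z'$. One has $\uu\subset\nn$. If $\theta\in\uu\cap\nn'$, then $\theta(y^ux^lv)\in y^u(x^{l+2}N+\pp N)$, so $\theta\in\uu'$. Thus $\dim\uu/\uu'\le\omega$.

Filter $\uu'\oplus V_{>0}$ so that its graded piece of degree $\gamma$ is $\mathrm{gr}_{\gamma+\xi}\uu'\oplus V_\gamma$. Let $\theta\in\uu$ have the lowest term $\theta_\gamma$. Then $1+\theta$ moves every point of $P$ by a vector of filtration at least $\gamma$, whose component of degree $\gamma$ is
$$
([\theta_\gamma,\sx^0],\ \theta_\gamma v^0).
$$
This linear map on $\mathrm{gr}_\gamma\uu$ is injective: an operator which commutes with $\sy^0$ and $\sx^0$ and kills $v^0$ is zero. Choose a subspace $C\subset\uu'\oplus V_{>0}$ whose graded pieces are complementary to the images of these maps. By induction on $\gamma$ (only finitely many degrees occur), every orbit of $1+\uu$ in $P$ meets $(\sx,v)+C$. It does so only once, as one sees from the lowest term of $\theta$. Moreover,
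$$
\dim C=\dim\uu'+(n-1)-\dim\uu\ge n-1-\omega\ge k.
$$
The operator $\sx$ and the space $C$ are found by solving linear equations. So they can be chosen algebraically in $\sy$ on the pieces $\Sigma_j$ of a finite partition of $\Sigma$. We get a bijective morphism $\coprod_j\Sigma_j\times\AA^{k_j}\to Z'$ with all $k_j\ge k$.
\end{proof}

In cohomology one gains somewhat more.

\begin{proposition}\label{fibre}
Let $I\in\cH_n$, and let $P(N)\subset\cH_n$ be the locally closed set of the ideals whose $\Lambda$-module is isomorphic to $N=S/I$. Then $\rH^i_c(P(N))=0$ for $i<2n-1-\rho(I)-\omega(I)$.
\end{proposition}

\begin{proof}
The space $P(N)$ is the quotient, by the free action of the group of units $E^\times$, of the set of pairs $(\sx,v)\in E\times N$ such that $\sx$ acts on $N_0$ as a regular nilpotent operator with the cyclic vector $v\bmod\pp N$.

The flags $\{\sx^lN_0\}$ of all these pairs are conjugate under $E^\times$. Indeed, each of them refines a fixed composition series of the $E$-module $N_0$. On a simple factor it is determined by the action of $\sx$, so it is the same on isomorphic factors. Finally, $E^\times$ maps onto the product of the general linear groups of the non-isomorphic simple factors.

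Hence $P(N)=(\nn^\circ\times N^\circ)/\bb^\times$. Here $\nn^\circ\subset\nn$ is the open set where all the subdiagonal entries are non-zero, and $N^\circ$ is the complement of the preimage of $F_1$. This is a complex manifold of dimension $n-\rho$.

Let $W^\circ$ be the image of $\nn^\circ$ in $\nn/\nn'$, a complement of hyperplanes. The projection $\nn^\circ\times N^\circ\to W^\circ\times(N_0/F_1\setminus0)$ is an affine bundle. The group $\bb^\times$ acts on its base through the torus $\bb^\times/(1+\nn)$ of dimension $\rho$, and this torus acts freely. Since $1+\nn$ is contractible, $P(N)$ is homotopy equivalent to the quotient of the base by the torus. This is a smooth affine variety of dimension $\omega+1-\rho$, so by the Andreotti--Frankel theorem it has no homology in higher degrees. By Poincar\'e duality, $\rH^i_c(P(N))=0$ for $i<2(n-\rho)-(\omega+1-\rho)$.
\end{proof}

\section{Generating series of Hilbert schemes.}

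Let $n\ge2$ and let $p_\epsilon$ be the point $x=\epsilon$, $y=0$. Consider the compact set $M\subset H^n_{\AA^d}$ of the subschemes with the cycle $(n-1)[0]+[p_\epsilon]$, $0\le\epsilon\le1$. Its fibres over $\epsilon=0$ and $\epsilon=1$ are $M_0=\cH_n$ and $M_1\cong\cH_{n-1}$. Since $M\setminus M_0\cong(0,1]\times\cH_{n-1}$ has no cohomology with compact supports, $\rH^*(M)=\rH^*(\cH_n)$. Restriction to $M_1$ therefore gives a map
$$
\sigma^*:\rH^*(\cH_n)\to\rH^*(\cH_{n-1}).
$$
It preserves the $c_i$, because the bundle with the fibre $S/I$ is defined on all of $M$.

\begin{proposition}\label{step}
Let the maxima below be taken over the pairs of integers $s,\tau\ge0$ with $ds+\tau(\tau+3)/2\le n-2$. Then
\begin{enumerate}
\item[{\rm(a)}] $[\cH_n]-[\cH_{n-1}]$ is divisible by $\LLL^{\,n-1-\max(s+\tau)}$;
\item[{\rm(b)}] $\rH^i(M,M_1)=0$ for $i<2n-2-\max(2s+\tau)$.
\end{enumerate}
\end{proposition}

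\begin{proof}
For $I\in M$ the module $\pp N$ is supported at the origin. Stratify $M$ by the upper semicontinuous functions $\dim N/\pp N$ and $\dim N/\pp^2N$. On a stratum, $I\mapsto\ker(\C[[x]]^e\to N_1)$ is a continuous map, algebraic on $M_0$, to the variety of lattices of a given colength in $\C[[x]]^e$.

This variety is filtered by its Bruhat cells (Iwahori orbits) $C_\beta$, $\beta\in\Z_{\ge0}^e$. The cell $C_\beta$ contains the lattice $L_\beta=\bigoplus x^{\beta_i}\C[[x]]\,y_i$. It is parametrized isomorphically by applying to $L_\beta$ a product of substitutions $y_i\mapsto y_i+zx^ly_j$ ($i\ne j$), with one parameter $z\in\C$ for each factor. Its dimension is at least $\lambda_1-\lambda_e-1$, where $\lambda$ is the decreasing rearrangement of $\beta$.

These substitutions are automorphisms of $\AA^d$ which fix the $x$-axis pointwise. They preserve $M$, the parameter $\epsilon$, and the property of being essential. So the part of the stratum lying over $C_\beta$ is $C_\beta\times M^\beta$, where $M^\beta$ is the fibre over $L_\beta$. The set $M^\beta$ is saturated. Indeed, the lattice is $L_\beta$ if and only if $N_1$ is the direct sum of the subspaces $y_iN_0$ and $\dim y_iN_0=\beta_i$.

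Let $I\in M^\beta\cap M_0$ be essential. Take $\tau$ from Proposition~\ref{endo} and put $s=\min(\lambda_e,\lambda_1-1)$. Then $\lambda_1-\dim C_\beta\le s+1$ and $\lambda_1+\sum\lambda_i\ge ds+2$. Hence $(s,\tau)$ is one of the pairs in the statement, and
\begin{align}
\dim C_\beta+(n-1-\omega)&\ge n-1-(s+\tau),\label{e1}\\
2\dim C_\beta+(2n-1-\rho-\omega)&\ge2n-2-(2s+\tau).\label{e2}
\end{align}

(a) By Proposition~\ref{lifts}, the non-essential ideals of $\cH_n$ are fibred over the set of those $J$ for which $n-\dim\pp/J>\alpha(J)$. The whole of $\cH_{n-1}$ is fibred over the same set. The fibres are affine spaces of the same dimensions, and both fibrations are piecewise trivial. So $[\cH_n]-[\cH_{n-1}]$ is the class of the set of essential ideals in $\cH_n$. Now apply Proposition~\ref{div} to the essential part of each $M^\beta\cap M_0$ and use (\ref{e1}).

(b) We have to bound $\rH^*_c(M')$ for $M'=M\setminus M_1$. We use the Leray spectral sequence with compact supports: if all the fibres of a continuous map of locally compact spaces have $\rH^i_c=0$ for $i<r$, then so has its source.

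Apply (R1) to the action of $GL_n$ on $e$-tuples of matrices. This filters $M^\beta\cap M'$ by closed subsets whose differences map continuously to geometric quotients. The non-empty fibres are the sets $M'(N)$ of all the ideals in $M'$ with a given $\Lambda$-module $N$.

If $N$ is essential, then $\epsilon=0$ on $M'(N)$. So $M'(N)=P(N)$, and Proposition~\ref{fibre} applies. If $N$ is not essential, consider the map $I\mapsto J=I\cap\pp$ on $M'(N)$. Here $a>\alpha(J)$. By Proposition~\ref{lifts} with $h=x^{a-1}(x-\epsilon)$, every non-empty fibre is the product of $[0,1)$ and an affine space. So $\rH^*_c(M'(N))=0$. The statement now follows from (\ref{e2}).
\end{proof}

Let $\nu(n)$ be as in (\ref{cong}), and let $g_n(\LLL)$ be the sum of the terms of degree less than $\nu(n)$ in the series $\prod_{i=1}^{n-1}(1-\LLL^i)^{-1}$.

\begin{theorem}\label{main}
Let $d\ge2$. There are classes $\varepsilon_n\in K_0(\Var)$, depending only on $d$ and $n$, such that $[\cH_n]=g_n(\LLL)+\LLL^{\nu(n)}\varepsilon_n$. Thus, for every smooth quasi-projective variety $X$ of dimension $d$,
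$$
\HH_X(t)=\Bigl(1+\sum_{n\ge1}\bigl(g_n(\LLL)+\LLL^{\nu(n)}\varepsilon_n\bigr)\,t^n\Bigr)^{[X]}.
$$
Moreover, the map $\Z[c_1,\ldots,c_{n-1}]\to\rH^*(\cH_n;\Z)$ is bijective in degrees at most $2\nu(n)-2$.
\end{theorem}

\begin{proof}
The exponent $d$ is given by Proposition~\ref{limit}. Put $k=\lceil\frac{d-1}dn-\frac{d-3}2\rceil$. We may assume that $k\ge1$, and one has $k\le n$. For an integer $\tau$,
$$
\frac{\tau(\tau+3)}2+\binom{d-1}2-d\tau=\frac{(\tau-d+1)(\tau-d+2)}2\ge0.
$$
So $ds+\tau(\tau+3)/2\le m-2$ implies $s+\tau\le(m-1)/d+(d-3)/2$. By Proposition~\ref{step}, for all $m>n$ one has $[\cH_m]\equiv[\cH_{m-1}]\bmod\LLL^k$, and $\sigma^*:\rH^i(\cH_m)\to\rH^i(\cH_{m-1})$ is bijective for $i\le2k-2$. Now take $m$ large and apply Proposition~\ref{limit}. Since $k\le n$, the factors $(1-\LLL^i)^{-1}$ and the classes $c_i$ with $i\ge n$ do not contribute. The formula for $\HH_X(t)$ follows from (\ref{glm}).
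\end{proof}

\begin{remark}
For $d=2$ the coefficient of $\LLL^k$ in $[\cH_n]$ is the number of partitions of $n$ into $n-k$ parts (\cite{ES}). So $\nu(n)$ is exact for all $n\ge2$. For $d\ge3$ it is natural to ask whether (\ref{cong}) holds modulo $\LLL^n$. We have not been able to prove or disprove this. The loss $n/d$ in our argument comes from the modules $(\Lambda/\pp^2)^s$, for which $n=ds$, $\omega=s-1$ and $C_\beta$ is a point.
\end{remark}

\section{Betti numbers of Hilbert schemes.}

From now on the coefficients are rational. Let $d\ge3$, and put $\kappa=3/2$ for $d\ge4$ and $\kappa=4/3$ for $d=3$. Let $\cC^n_X$ be the stack of coherent sheaves of length $n$ on $X$. Its cohomology is the $GL_n$-equivariant cohomology of the space of such sheaves with a basis of global sections. For curves and surfaces it was computed in \cite{Hei} and \cite{KV}.

\begin{theorem}\label{global}
Let $X$ be a smooth connected quasi-projective variety of dimension $d\ge3$, with Betti numbers $b_j$. For $i\le\kappa n-(\kappa-1)b_1-2$ the morphism $Z\mapsto\mathcal O_Z$ induces an isomorphism
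$$
\rH^i(H^n_X)\cong\rH^i(\cC^n_X)\cong\rH^i\bigl(S^n(X\times\C P^\infty)\bigr).
$$
In particular, for these $i$ the number $(-1)^ib_i(H^n_X)$ is the coefficient of $z^it^n$ in
$$
\prod_{k\ge0}\ \prod_{j\ge0}\,\bigl(1-z^{2k+j}t\bigr)^{-(-1)^jb_j}.
$$
\end{theorem}

\begin{proof}
{\em The local algebras.} Let $B\subset\C^d$ be a ball around the origin and let $H^n_B$ be the space of subschemes supported in $B$. The Hilbert--Chow morphism is proper and commutes with dilations, so $\rH_*(H^n_B)=\rH_*(\cH_n)$. The space of holomorphic embeddings of several disjoint balls into $B$ is connected. Hence disjoint union makes $A=\bigoplus_{n\ge0}\rH_*(\cH_n)$ a graded commutative algebra. We call $n$ the weight and denote the degree in $A$ by $q$. Multiplication by the class $\sigma$ of one point is dual to $\sigma^*$.

Sheaves supported in $B$ are given by commuting matrices with the joint spectrum in $B$, and these contract equivariantly to zero. So for sheaves one gets the algebra $A'=\bigoplus_n\rH_*(BGL_n)$. It is polynomial, with one generator of weight $1$ in each even degree. By Theorem~\ref{main} the homomorphism $A\to A'$ becomes bijective after inverting $\sigma$.

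Let $\bar A$ be the cone of the multiplication by $\sigma$ on $A$. Its homology is zero in weight $1$ and is $\rH_*(M,M_1)$ in weight $n\ge2$. Since $2\tau\le\tau(\tau+3)/2$, Proposition~\ref{step}(b) gives:
\begin{equation}\label{line}
\text{in weight $n\ge1$ the homology of $\bar A$ lies in degrees at least $\kappa n-1$.}
\end{equation}
The same is true for $A'$.

{\em The spectral sequences.} Triangulate $X$. Let $X_\bullet$ be the resulting simplicial set and let $x_0$ be a vertex. Let $L(A)$ be the simplicial algebra $p\mapsto A^{\otimes X_p}$ (almost all factors equal to $1$), whose faces multiply the factors \cite{Pir}.

Consider the Leray spectral sequence of $H^n_X\to S^nX$. The stalk of the direct image at $\sum n_jx_j$ is dual to $\bigotimes_jA_{n_j}$, and the maps between nearby stalks are dual to the multiplication. The multiplicities $n_j$ are constant on the open cells of $S^nX=|S^nX_\bullet|$. Computing with cellular cochains and dualizing, we find that the page $\mathrm E^2$ is the homology of $L(A)$ in weight $n$.

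In the same way $L(A')$ gives the page $\mathrm E^2$ for $\cC^n_X\to S^nX$. The direct sum map $(X\times B\C^*)^n\to\cC^n_X$ identifies the direct images for $\cC^n_X$ with the $S_n$-invariants of those for $(X\times B\C^*)^n$. Indeed, on stalks this is the usual description of $\rH^*(BGL_m)$ by symmetric polynomials. Hence the spectral sequence for $\cC^n_X$ degenerates, and $\rH^*(\cC^n_X)=\rH^*(S^n(X\times\C P^\infty))$.

It is therefore enough to prove that $L(A)\to L(A')$ is bijective on homology in the stated total degrees. The differentials for $H^n_X$ which start or end in these degrees then vanish by naturality.

{\em A vanishing line.} Let $\sigma_0\in L(A)$ be the element $\sigma$ placed at $x_0$. We claim that the cone of $\sigma_0$ on $L(A)$ has no homology of weight $n$ in degrees
\begin{equation}\label{line2}
i<\kappa n-\delta,\qquad\delta=1+(\kappa-1)b_1 .
\end{equation}
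Take a minimal free differential graded resolution $\widetilde A=\Sym(\Q\sigma\oplus V)\to A$. Then $\Sym V=\widetilde A/\sigma$ is a minimal model of $\bar A$. The shifted space $V[1]$ embeds into the homology of the bar construction of $\bar A$. By (\ref{line}), this homology lies in degrees at least $\kappa$ times the weight.

The cone is equivalent to $L(\widetilde A)/\sigma_0$. Filter the latter by the total weight of the factors outside $x_0$. By the Eilenberg--Zilber theorem, the homology of the associated graded complex is a subquotient of
$$
\rH_*(\bar A)\otimes\Sym\bigl((\Q\sigma\oplus V)\otimes\widetilde\rH_*(X)\bigr).
$$
Since $X$ is connected, all the generators of the second factor have degree at least $\kappa$ times the weight, except for $\sigma\otimes\rH_1(X)$. These are $b_1$ exterior generators of weight $1$ and degree $1$. Together with (\ref{line}) this proves the claim. The same argument applies to $A'$.

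{\em Localization.} Put $R=L(\Q[\sigma])$. The map $R[\sigma_0^{-1}]\to L(\Q[\sigma^{\pm1}])$ is the map of chains induced by $\Z\times S^\infty X\to\Z[X]$, where $\Z[X]$ is the free abelian group on $X$. This is a weak equivalence by the Dold--Thom theorem \cite{DT}. Both algebras are flat over $R$ in each simplicial degree. So the bar resolution shows that the map stays an equivalence after tensoring over $R$ with $L(A)$. Thus $L(A)[\sigma_0^{-1}]\simeq L(A[\sigma^{-1}])$, and the same holds for $A'$. Consequently the cone $K$ of $L(A)\to L(A')$ becomes acyclic after inverting $\sigma_0$.

By (\ref{line2}), the map $\sigma_0:\rH_i(K_m)\to\rH_i(K_{m+1})$ is injective for all $m\ge n$ as soon as $i+1<\kappa(n+1)-\delta$. Hence $\rH_i(K_n)=0$ for such $i$. So $L(A)\to L(A')$ is bijective on homology of weight $n$ and degree $i$ whenever $i+2<\kappa(n+1)-\delta$. Since $\kappa>1$, this includes the stated range.
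\end{proof}

The isomorphism $\rH^i(\cC^n_X)\to\rH^i(H^n_X)$ comes from an algebraic morphism. So it respects cup products and mixed Hodge structures.

\begin{theorem}\label{sharp}
Let $d\ge4$ and $X=\C^*\times\C^{d-1}$. For every $m\ge0$ there are $n\in\{4m+2,4m+3\}$ and $i\le6m+3$ such that $\rH^i(\cC^n_X)\to\rH^i(H^n_X)$ is not bijective. Thus the factor $\kappa=3/2$ in Theorem~\ref{global} cannot be increased.
\end{theorem}

\begin{proof}
Let $X'\subset X$ be the product of $\C^*$ and a closed ball. By the description of $\mathrm E^2$ above, $H^{n-1}_{X'}$ and $H^{n-1}_X$ have the same homology. Adding a point $x_0\notin X'$ embeds $H^{n-1}_{X'}$ into $H^n_X$. The page $\mathrm E^2$ of the Leray spectral sequence of this pair is the homology, in weight $n$, of the cone of $\sigma_0$ on $L(A)$. By (\ref{line2}) it vanishes in total degrees less than $3(n-1)/2$. We shall find its lowest row, that is, the part with the least $q$.

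The part of $\rH_*(\bar A)$ with $q\le n$ is spanned by $1$ and by one class $\zeta$ with $n=q=2$. For $n\ge5$ this follows from (\ref{line}), since $q$ differs from the total degree in $\bar A$ by at most $1$. For $n\le4$ it follows from Theorem~\ref{main} with $\nu\ge4$. Indeed, the cokernel of $\rH_*(BGL_{n-2})\to\rH_*(BGL_{n-1})$ starts in degree $2n-2$, and the kernel is zero.

Choose $\widetilde A$ homogeneous with respect to $q$. The bar construction shows that $q\ge n$ on $V$. The part of $\Sym V$ with $q=n$ is then a free resolution of $\Q[\zeta]/(\zeta^2)$.

Since $X$ is homotopy equivalent to a circle, $L(\widetilde A)$ is equivalent to the Hochschild complex of $\widetilde A$ (\cite{Pir}). By the Hochschild--Kostant--Rosenberg theorem this is equivalent to the algebra of differential forms on $\widetilde A$ (\cite{Lod}). Modulo $\sigma$, all its generators have $q\ge n$, except for the exterior generator $d\sigma$, which has $n=1$ and $q=0$. So the lowest row is $q=n-1$, and it is equal to
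$$
d\sigma\cdot\mathrm{HH}_*\bigl(\Q[\zeta]/(\zeta^2)\bigr).
$$
The group $\mathrm{HH}_{2m}(\Q[\zeta]/(\zeta^2))$ contains the non-zero class $\zeta^{\otimes(2m+1)}$. It gives a class in $\mathrm E^2$ with $n=4m+3$, $q=4m+2$ and total degree $6m+3=3(n-1)/2$. No differential can hit this class, since it is in the lowest row. No differential can be non-zero on it, since it is in the lowest total degree. Hence
$$
\rH_{6m+3}\bigl(H^{4m+3}_X,H^{4m+2}_{X'}\bigr)\ne0 .
$$

On the other hand, $\bigoplus_n\rH_*(\cC^n_X)=\Sym\rH_*(S^1\times\C P^\infty)$. On this algebra the multiplication by $\sigma$ is injective, and its cokernel in weight $n$ starts in degree $2n-1$. So the corresponding relative group for sheaves vanishes in degree $6m+3$. The five lemma completes the proof.
\end{proof}

\end{document}
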